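\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}[section]

\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dinfty}{\Delta_\infty}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\ol}{\overline}
\newcommand{\para}[1]{\vspace{3mm}\noindent\textbf{#1.}}

\title[Anisotropic Calder\'on problem for the infinity Laplacian]{The anisotropic Calder\'on problem for the infinity Laplacian with data on one boundary patch}
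\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation $\Dinfty u=0$ on a compact Riemannian manifold, with inputs and measurements confined to an arbitrary open part of the boundary. We prove that these data determine every smooth compact surface up to isometry. In dimensions $n\ge3$, they determine every real-analytic manifold, and every manifold with a generic smooth metric, among all smooth manifolds. Nothing is assumed about the topology, the convexity of the boundary, or the geodesic flow. The main ingredient is a Runge approximation theorem for infinity harmonic functions, which we prove by constructing exact exponentially growing solutions in hodograph variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary. Its infinity Laplacian is
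\[
\Dinfty u=\nabla^2u(\nabla u,\nabla u)=\tfrac12\langle\nabla u,\nabla|\nabla u|^2\rangle .
\]
This operator has no divergence structure, and its coefficient matrix has rank at most one. Viscosity solutions of $\Dinfty u=0$ are called infinity harmonic. They are the absolutely minimizing Lipschitz extensions \cite{Ar67,Je} and the value functions of tug-of-war \cite{PSSW}. Both descriptions involve only the distance function, so the natural unknown in the equation is the metric.

For $f\in C(\partial M)$, the problem
\[
\begin{cases}\Dinfty u=0&\text{in }M^\circ,\\ u=f&\text{on }\partial M\end{cases}
\]
has a unique viscosity solution $u^f$. If $f$ is smooth, then $u^f$ is differentiable at every boundary point (Lemma~\ref{lem:bdry}). Given a nonempty open set $\Gamma\subset\partial M$, we define the local Dirichlet-to-Neumann (DN) map by
\[
\Lambda_g^\Gamma f=\partial_\nu u^f|_\Gamma,\qquad f\in C_c^\infty(\Gamma).
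\]

\begin{question}\label{Q}
Does $\Lambda_g^\Gamma$ determine $(M,g)$ up to an isometry fixing $\Gamma$?
\end{question}

We answer this question completely for $n=2$. For $n\ge3$, we answer it when one of the two manifolds being compared is real-analytic or generic, the other being an arbitrary smooth manifold.

\para{Earlier literature}
For the linear equation, Calder\'on's problem \cite{Ca} was solved for scalar conductivities in dimensions $n\ge3$ in \cite{SU}. Real-analytic manifolds, and surfaces up to a conformal factor, were treated in \cite{LeU,LaU}. The recent preprint \cite{OAI} proves uniqueness for smooth metrics in dimensions $n\ge3$ from one patch.

The problem for the $p$-Laplacian with $p<\infty$ was introduced in \cite{SZ}. Smooth scalar weights were recovered in the plane in \cite{CF}, and in higher dimensions in \cite{QXZZ}, which also reports independent work of Colbrook. C\^arstea, Kar and Mishra \cite{CKM} recovered the metric of an oriented surface from full data for $p\ne2$. These interior results linearize at a solution without critical points and obtain a uniformly elliptic equation. For $p=\infty$ this step is not available.

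The inverse problem for $p=\infty$ was first studied by Lin \cite{Lin}, whose paper is our starting point. He recovers a positive potential in $-\Dinfty u+qu=0$ on a known convex Euclidean domain, using measurements on the whole boundary and a reduction to the X-ray transform. We know of no earlier result on the recovery of the principal part.

A Runge theorem for the Euclidean $p$-Laplacian with $1<p<\infty$ was recently proved in \cite{Run}. To our knowledge the case $p=\infty$ is new even in $\R^2$. The use of Runge approximation to move measurements into the interior goes back to Kohn and Vogelius \cite{KV}.

Our exponential solutions are $p=\infty$ counterparts of Wolff's solutions \cite{Wo} and of their modulated versions in \cite{QXZZ,CKM}. In the flat plane, Xu \cite{Xu} constructs infinity harmonic functions from the support functions of curves with cusps, extending examples of Aronsson \cite{Ar84}. We use the same variables on surfaces. Other borrowed arguments are credited where they appear.

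\para{Difficulties and ideas of the proof}
There are two main difficulties. First, asymptotics along chords do not suffice. If $M$ is the complement of a small ball in a closed manifold, shortest paths between boundary points never enter the interior. Second, two different infinity harmonic functions can agree on an open set; see \cite{Xu}. Thus Cauchy data cannot be continued inward by unique continuation, and the duality proof of Runge's theorem has no analogue.

We use a consequence of the degeneracy instead. Changing the boundary values where the slope is small has no effect at all where the slope is large (Lemma~\ref{lem:dec}). A region of very large slope therefore acts as a wall carrying fixed Dirichlet data.

To build walls, we construct solutions $U_\eps$ with $|\nabla U_\eps|\approx e^{\phi/\eps}$. They are not $C^2$, but the graphs of their differentials are regular Lagrangian submanifolds. We prove that a bounded perturbation of $U_\eps$ is transported along the gradient lines of $\phi$. This lets us prescribe the values of a solution on the front $\{\phi=0\}$ from behind. Repeating this step pushes singularities out of the manifold and proves the Runge theorem.

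For the inverse problem, we place a wall at depth $\rho$ in the first manifold. Equality of the data forces a wall at the same depth in the second manifold, although no Runge theorem is known there. A second-order expansion between the boundary and the wall then determines the metric near the boundary. Finally, we carry the measurements into the interior through thin channels between walls, and repeat the local argument.

\para{Mathematical formulation and main results}
A relatively open set $O\subset M$ is called \emph{accessible} if each of its components meets $\partial M$. Its boundary relative to $M$ is denoted by $\Fr O$.

\begin{definition}\label{def:R}
The manifold $(M,g)$ has the \emph{Runge property} if the following holds. Whenever $O$ is accessible and $v\in C(M)$ is infinity harmonic in $M^\circ\setminus\ol O$, there are $u_k\in C(M)$, infinity harmonic in $M^\circ$, such that $u_k\to v$ uniformly on $M\setminus O$.
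\end{definition}

\begin{theorem}[Runge approximation]\label{thm:R}
The Runge property holds
\begin{enumerate}[\rm(i)]
\item for every smooth metric if $n=2$;
\item for every smoothly bounded compact domain in a real-analytic Riemannian manifold;
\item on every $M$, for a residual set of metrics in the $C^\infty$ topology.
\end{enumerate}
\end{theorem}

In the next statements $(M_1,g_1)$ and $(M_2,g_2)$ are manifolds as above, and $\Gamma$ is identified, by diffeomorphisms, with a nonempty open subset of each boundary. The induced metrics on $\Gamma$ are not assumed to agree.

\begin{theorem}[Uniqueness from one patch]\label{thm:main}
Suppose that $(M_1,g_1)$ has the Runge property and that $\Lambda^\Gamma_{g_1}=\Lambda^\Gamma_{g_2}$. Then there is a smooth isometry $F:M_1\to M_2$ with $F|_\Gamma=\mathrm{Id}$. In particular, this holds for any two smooth surfaces, and in every dimension if $(M_1,g_1)$ is as in Theorem~\ref{thm:R}{\rm(ii)} or {\rm(iii)}.
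\end{theorem}

The conclusion persists in the presence of an unknown potential. Here normal derivatives are understood as upper Dini derivatives.

\begin{corollary}[Unknown potentials]\label{cor:q}
Let $(M_1,g_1)$ have the Runge property, and let $0\le q_j\in C(M_j)$. Suppose that for every $f\in C_c^\infty(\Gamma)$ there are arbitrarily large $t$ for which the equations $-\Dinfty u+q_ju=0$ on $M_j$, $j=1,2$, have viscosity solutions with boundary values $tf$ and equal normal derivatives on $\Gamma$. Then the conclusion of Theorem~\ref{thm:main} holds.
\end{corollary}

\begin{corollary}[Approximation by entire solutions]\label{cor:entire}
Let $K\subset\R^n$, $n\ge2$, be compact with connected complement. Every $v\in C(K)$ that is infinity harmonic in $\Int K$ is a uniform limit on $K$ of infinity harmonic functions on $\R^n$.
\end{corollary}

We do not prove that every smooth metric in dimension $n\ge3$ has the Runge property. By Theorem~\ref{thm:main}, this would settle the remaining case of Question~\ref{Q}. Corollary~\ref{cor:q} makes no claim about the potentials.

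\para{Organization of the paper}
Section~\ref{sec:forward} contains the forward theory and the decoupling lemma. Section~\ref{sec:wolff} constructs the exponential solutions, and Section~\ref{sec:runge} proves the Runge theorem. Section~\ref{sec:local} determines the metric near a measurement surface. Section~\ref{sec:global} moves this surface through the manifold and proves uniqueness.

\section{The forward problem and the decoupling of large slopes}\label{sec:forward}

We regard $M$ as a domain in a closed connected Riemannian manifold $N$ with distance $d$. Let $G\subsetneq N$ be open. A \emph{solution} in $G$ is a function in $C(\ol G)$ that is infinity harmonic in $G$. Subsolutions satisfy $\Dinfty u\ge0$. We use the following known facts; see \cite{Je,CEG,AS} for $\R^n$, and \cite{CDP,PSSW,AMP} for length spaces and manifolds.

\begin{proposition}[Well-posedness and comparison]\label{prop:known}\leavevmode
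\begin{enumerate}[\rm(i)]
\item Every $f\in C(\partial G)$ is the trace of a unique solution, which is $L$-Lipschitz if $f$ is. A continuous subsolution that lies below a continuous supersolution on $\partial G$ does so in $G$.
\item If $u$ is a solution, $z\notin G$, $a\ge0$, and $u\le c+a\,d(\cdot,z)$ on $\partial G$, then the same inequality holds in $G$.
\end{enumerate}
\end{proposition}

Property (ii) is called comparison with cones. It holds for the distance of any extension of $g|_{\ol G}$. It implies that solutions are locally Lipschitz, with $|\nabla u(x)|\le r^{-1}\osc_{B(x,r)}u$ if $B(x,r)\subset G$. If $u\ge0$, it gives $u\ge u(x)(1-d(\cdot,x)/r)$ on this ball, and hence the strong maximum principle and Hopf's lemma. Uniform limits of solutions, also for smoothly converging metrics, are solutions. By (i), solutions therefore depend continuously on the metric.

For $x\in\ol G$, set $L_u(x)=\lim_{r\to0}\|\nabla u\|_{L^\infty(G\cap B(x,r))}$. If $u$ is $L$-Lipschitz on $\partial G\cap B(x,r)$ and $\osc_{G\cap B(x,r)}u\le Lr$, then
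\begin{equation}\label{eq:lip}
L_u(x)\le8L .
\end{equation}
Indeed, let $x'\in G$ be close to $x$, and let $z\in\partial G$ be nearest to $x'$. If $d(x',z)\ge r/4$, use the interior estimate. Otherwise, comparison with cones gives $|u-u(z)|\le2L\,d(\cdot,z)$ in $G\cap B(z,r/2)$, and we use the interior estimate on $B(x',d(x',z))$.

Let $\cS_\lambda(u)$ be the set of points of $G$ at which $u$ is differentiable and $|\nabla u|>\lambda$. The next lemma is close in spirit to the patching theorem of \cite{CGW}. Its proof adapts the argument of Armstrong and Smart \cite{AS}.

\begin{lemma}[Decoupling]\label{lem:dec}
Let $u,v$ be solutions in $G$ and let $\lambda>0$. Suppose that $\max(L_u,L_v)<\lambda$ at every point of $\partial G$ where $u\ne v$. Then $u=v$ on $\cS_\lambda(u)\cup\cS_\lambda(v)$. Consequently, almost everywhere in $G$,
\[
|\nabla(u-v)|\le2\lambda,\qquad|\nabla v|\le\max(\lambda,|\nabla u|).
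\]
\end{lemma}

\begin{proof}
Let $u^s(x)=\max_{\ol B(x,s)}u$ and $v_s(x)=\min_{\ol B(x,s)}v$. Put $A=u^{2s}-u^s$, $B=v_s-v_{2s}$ and $D=u^s-v_s$. Where $d(\cdot,\partial G)\ge2s$, comparison with cones gives $u^s-u\le A$ and $v-v_s\le B$. Hence a given $x_0\in\cS_\lambda(u)\cup\cS_\lambda(v)$ belongs, for small $s$, to the compact set
\[
E_s=\{x\in G:\ d(x,\partial G)\ge2s,\ \max(A,B)(x)\ge\lambda s\}.
\]
Among the maximum points of $D$ on $E_s$, choose $x=x_s$ with $u^s(x)$ largest. We claim that $d(x,\partial G)<3s$.

Suppose not. If $A(x)\ge B(x)$, choose $y\in\ol B(x,s)$ with $u^s(y)=u^{2s}(x)$. Then $A(y)\ge u^s(y)-u(y)\ge A(x)$, so $y\in E_s$. Also $v_s(y)\le v(x)\le v_s(x)+B(x)$. Thus $D(y)\ge D(x)$ and $u^s(y)>u^s(x)$, a contradiction. If $B(x)>A(x)$, choose $y\in\ol B(x,s)$ with $v_s(y)=v_{2s}(x)$. In the same way, $y\in E_s$ and $D(y)\ge D(x)+B(x)-A(x)>D(x)$. This proves the claim.

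A subsequence of $x_s$ therefore converges to some $x_*\in\partial G$ as $s\to0$. Since $x_s\in E_s$, we have $\max(L_u,L_v)(x_*)\ge\lambda$. Hence $(u-v)(x_0)\le(u-v)(x_*)=0$. Exchanging $u$ and $v$ proves the first assertion. The others follow because $\nabla u=\nabla v$ almost everywhere on $\{u=v\}$.
\end{proof}

A sequence $u_k$ is called \emph{steep} in an open set $O$ if $\osc_Bu_k\to\infty$ for every ball $B\subset O$.

\begin{corollary}[Rigidity of walls]\label{cor:wall}
Let $u_k,\tilde u_k$ be solutions in $G$ whose boundary values differ by uniformly bounded functions supported in a compact set $K\subset\partial G$. Suppose that, near $K$, the $u_k$ are uniformly bounded and both sets of boundary values are uniformly Lipschitz. If $u_k$ is steep in $O\subset G$ and $\ol O\cap K=\emptyset$, then $\tilde u_k-u_k\to0$ uniformly on $\ol O$.
\end{corollary}

\begin{proof}
By comparison, $\tilde u_k-u_k$ is uniformly bounded. By \eqref{eq:lip}, Lemma~\ref{lem:dec} applies with a fixed $\lambda$. The differences, extended by zero outside $G$, are thus uniformly Lipschitz near $\ol O$. They have a zero in any given ball in $O$ for large $k$.
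\end{proof}

In $\R^n$, part (i) of the next lemma is due to Wang and Yu \cite{WY}. The barriers in part (ii), in Lemma~\ref{lem:ray} and in Section~\ref{sec:local} are variants of the chord-tube barriers of \cite{Lin}.

\begin{lemma}[Boundary derivatives]\label{lem:bdry}
Suppose that $G=\{x_n>0\}$ in smooth coordinates centered at $y\in\partial G$. Let $u$ be a solution whose boundary values are smooth near $y$.
\begin{enumerate}[\rm(i)]
\item The function $u$ is differentiable at $y$, and $L_u(y)=|\nabla u(y)|$.
\item Suppose that, near $y$, $g_k\to g$ smoothly, $u_k\to u$ uniformly, the boundary values converge in $C^2$, and $|\Delta_{\infty,g_k}u_k|\le1$ in the viscosity sense. If $y_k\to y$ in $\partial G$, $s_k\downarrow0$, and $e$ points inward, then
\[
\frac{u_k(y_k+s_ke)-u_k(y_k)}{s_k}\to du(y)e .
\]
In particular, if the $u_k$ are solutions with smooth boundary values, then $du_k\to du$ uniformly on $\partial G$ near $y$.
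\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $g(y)$ is Euclidean and $u(y)=0$. Let $\xi'$ be the tangential gradient at $y$.

(i) By \eqref{eq:lip}, $S=L_u(y)$ is finite. Any limit $v$ of $u(rx)/r$ as $r\to0$ is $S$-Lipschitz on the half-space and equals $\xi'\cdot x'$ on its boundary. If $S=|\xi'|$, the Lipschitz bounds from distant points of the line $\R\xi'$ force $v=\xi'\cdot x'$.

Let $S>|\xi'|$, and choose $x_k\to y$ with $|\nabla u(x_k)|\to S$. Comparison with cones gives $z_k^\pm\in\partial(G\cap B(y,r))$ such that
\[
\pm\bigl(u(z_k^\pm)-u(x_k)\bigr)\ge|\nabla u(x_k)|\,d(x_k,z_k^\pm).
\]
For small $r$ and large $k$, these points cannot both lie on $\partial G$. Hence $\max_{\partial B(y,r)\cap\ol G}|u|\ge Sr$. For every $R$ there is therefore $z_R$ with $|z_R|=R$ and $|v(z_R)|=SR$.

Suppose that $v(z_R)=SR$ and $z_R/R\to e$ along a sequence $R\to\infty$. Then $v(x)\ge SR-S|x-z_R|\to Se\cdot x$. The boundary values force $Se=(\xi',a)$ with $a=(S^2-|\xi'|^2)^{1/2}$. The Lipschitz bound along the direction $e$ then gives $v=Se\cdot x$. The other sign gives $v=\xi'\cdot x'-ax_n$. Since $u(re_n)/r$ is continuous in $r$, only one of these limits occurs.

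(ii) Let $a>\partial_nu(y)$, $a\ne0$, and choose $K$ with $Ka^2\ge|\xi'|^2+1$. Let $\xi_k'$ be the tangential gradient of $u_k$ at $y_k$. With $x$ measured from $y_k$, consider on the half-ball of radius $r$ the function
\[
\psi_k=u_k(y_k)+\xi_k'\cdot x'+ax_n+\frac\kappa r\bigl(|x'|^2-Kx_n^2\bigr).
\]
Choose $\kappa$ small, with $\kappa(K+1)\le a-\partial_nu(y)$, then $r$ small, and then $k$ large. We obtain $\Delta_{\infty,g_k}\psi_k\le-\kappa/r<-1$, and $\psi_k\ge u_k$ on the flat face. On the hemisphere, (i) gives $\psi_k-u_k\ge\kappa r/2$. Hence $u_k\le\psi_k$. Let $a\downarrow\partial_nu(y)$, and apply the same argument to $-u_k$.
\end{proof}

\begin{lemma}[Strictness along a ray]\label{lem:ray}
Let $g=dr^2+\gamma(y,r)$ on the tube $\{|y|\le\delta,\ 0\le r\le L\}$, and let $\tau\ne0$. Let $v\ge\tau r$ be a solution in the tube with $v=0$ on $\{r=0\}$ and $v(0,L)>\tau L$. Then $\partial_rv(0,0)>\tau$.
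\end{lemma}

\begin{proof}
Shrink $\delta$ so that $v>\tau L$ on $\{r=L\}$, and put $\kappa'=\delta^2/(L+L^2)$. For small $\kappa>0$, the function $\tau r+\kappa(\kappa'(r+r^2)-|y|^2)$ lies below $v$ on the boundary of the tube. Its infinity Laplacian is $2\kappa\kappa'\tau^2+O(\kappa^2)>0$, so it lies below $v$ throughout.
\end{proof}

\section{Exponential solutions and the transport of mean values}\label{sec:wolff}

Our model solution is given parametrically, for $(t,\theta,\zeta)\in\R\times\R\times\R^{n-2}$, by
\begin{equation}\label{eq:model}
X^W=\Bigl(t-\tfrac12\sin^2\theta,\ \tfrac12(\theta-\sin\theta\cos\theta),\ \zeta\Bigr),\qquad\xi^W=e^t(\cos\theta,-\sin\theta,0).
\end{equation}
The map $X^W$ is a homeomorphism of $\R^n$ with Jacobian $\sin^2\theta$. The pair $(X^W,\xi^W)$ is an embedding into $T^*\R^n$, and $\xi^W\cdot dX^W=d(e^t\cos\theta)$. We call the points with $\cos\theta=1$ \emph{crests}, and those with $\cos\theta=-1$ \emph{troughs}.

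\begin{definition}\label{def:W}
Let $B$ be an open cube with coordinates $z=(s,y,\zeta)$. Let $X_0$ be a diffeomorphism of $B$ onto an open subset of a chart of $N$, and put $\phi=s\circ X_0^{-1}$. A \emph{Wolff family with phase $\phi$} consists of $C^4$ maps $(X_\eps,\xi_\eps):B\to T^*N$, for a sequence $\eps\to0$, with the following properties.
\begin{enumerate}[\rm(W1)]
\item The form $\xi_\eps\cdot dX_\eps$ is closed, $|\xi_\eps|=e^{s/\eps}$, and $\partial_yX_\eps$ is a multiple of $\xi_\eps^\sharp$.
\item $X_\eps\to X_0$ locally uniformly.
\item If $z_\eps\to z_0\in B$ along a subsequence, then along a further subsequence
\[
\hat z\mapsto\Bigl(\frac{X_\eps(z_\eps+\eps\hat z)-X_\eps(z_\eps)}\eps,\ \frac{\xi_\eps(z_\eps+\eps\hat z)}{|\xi_\eps(z_\eps)|}\Bigr)
\]
converges in $C^2_{\rm loc}$ to a map $(\hat X,\hat\xi)$ with $|\hat X-dX_0(z_0)\hat z|\le C$, for a fixed $C$. This limit becomes \eqref{eq:model} after an affine change of $\hat z$, multiplication of $\hat\xi$ by a positive constant, and an affine similarity $T_{X_0(z_0)}N\to\R^n$ taking the direction of $\nabla\phi$ to that of $e_1$.
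\end{enumerate}
\end{definition}

\begin{proposition}[Existence of Wolff families]\label{prop:exist}
Let $A\subset N$ be a closed domain with smooth boundary, and let $x_0\in\partial A$. Suppose that $n=2$, or that $g$ is real-analytic near $x_0$. Then there is a Wolff family near $x_0$ with $\phi(x_0)=0$ and $\{\phi\ge0\}\subset\Int A\cup\{x_0\}$.
\end{proposition}

\begin{proof}[Proof for $n=2$]
Take a conformal coordinate $w=x_1+ix_2$ centered at $x_0$, with $e_1$ the inward normal direction of $A$. After replacing $w$ by $w+Kw^2$ with $K$ large, we have $\{x_1\ge0\}\subset\Int A\cup\{0\}$ near $0$. There $g=e^{2\sigma}|dx|^2$, and we may take $\sigma\in C_c^\infty(\R^2)$.

Put $(t,\theta)=(s,y)/\eps$, $T=(\cos\theta,-\sin\theta)$ and $T'=dT/d\theta$. For a function $h(t,\theta)$, define
\[
Z=hT'-h_\theta T,\qquad X_\eps=\eps Z,\qquad\xi_\eps=e^{t+\sigma(\eps Z)}T,\qquad a=-h-h_{\theta\theta}.
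\]
Then $Z_\theta=aT$ and $Z_t=h_tT'-h_{t\theta}T$. Thus (W1) reduces to the closedness of $e^{t+\sigma}(a\,d\theta-h_{t\theta}\,dt)$, which is the equation
\begin{equation}\label{eq:h}
Ph=\eps\,a\,h_t\,d\sigma(\eps Z)T',\qquad P=\partial_t+\partial_\theta^2+1 .
\end{equation}
The function $h^W=X^W\cdot T'$ gives $Z=X^W$, $a=h_t=-\sin\theta$ and $Ph^W=0$.

We invert $P$ on a shifted lattice, as H\"ahner \cite{Ha} did for Faddeev's operator. Let $1/\eps$ be an integer. Consider real functions with period $2\pi/\eps$ in $\theta$ that change sign under $t\mapsto t+2\pi/\eps$. Let $\|\cdot\|$ be the $H^8$ norm on the square $|t|,|\theta|<\pi/\eps$. The frequencies $\tau$ dual to $t$ lie in $\eps(\mathbb Z+\frac12)$, so the symbol of $P$ satisfies $|i\tau+1-\omega^2|\ge\max(|\tau|,|1-\omega^2|)\ge\eps/2$. Hence $v=P^{-1}F$ obeys
\[
\|v_t\|+\|v+v_{\theta\theta}\|+\eps\|v\|+\eps\|v_\theta\|\le C\|F\| .
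\]
For $h=h^W+v$, the functions $a+\sin\theta$, $h_t+\sin\theta$ and $\eps(Z-X^W)$ are therefore uniformly bounded linear functions of $F$.

Fix $\chi\in C_c^\infty((-\pi,\pi)^2)$ equal to one near $0$, and consider the map
\[
F\mapsto\eps\,\chi(\eps t,\eps\theta)\,a\,h_t\,d\sigma(\eps Z)T' .
\]
Its value at $F=0$ has norm $O(1)$, because the square has area $O(\eps^{-2})$. The product and composition estimates in $H^8$ hold uniformly in $\eps$, so its Lipschitz constant on any fixed ball is $O(\eps)$. It thus has a fixed point with $\|F\|\le C$ and $\|F\|_{L^\infty}\le C\eps$. This solves \eqref{eq:h} where $\chi=1$.

Let $B$ be a small square about $0$. Translate $v_t$ and $v+v_{\theta\theta}$ by arbitrary points of $B/\eps$. Subsequences converge in $C^6_{\rm loc}$ to functions in $L^2(\R^2)$ annihilated by $P$. These limits vanish, since the symbol of $P$ has only two zeros. Hence $dZ-dX^W\to0$ in $C^5$, uniformly at bounded distance from $B/\eps$. Similarly, limits of translates of $\eps(Z-X^W)$ are constant and belong to $L^2$, so they vanish. This proves (W2) and (W3), with $X_0=(s,y/2)$ and $\phi=x_1$.
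\end{proof}

\begin{proof}[Proof in the analytic case]
Use normal coordinates at $x_0$, with $e_1$ the inward normal of $A$. For a map $X(s,y,\zeta)$, let $\Pi$ be the plane orthogonal to the vectors $X_{\zeta_j}$. Let $J=J(X,X_\zeta)$ be the skew endomorphism that annihilates these vectors and rotates $\Pi$ by a right angle. We solve
\begin{equation}\label{eq:CK}
X_y=\langle JT,X_s\rangle T,\qquad\eps\nabla_yT=JT .
\end{equation}
On $y=0$ we prescribe $X=(s-Ks^2+K|\zeta|^2,0,\zeta)$, and take for $T$ a unit normal of $\{x_2=0\}$. We orient $J$ so that $Je_1=-e_2$ at the origin.

To remove the singular term, put $\theta=y/\eps$ and $T=e^{\theta J}S$, where
\[
e^{\theta J}=I+\sin\theta\,J+(1-\cos\theta)J^2 .
\]
The second equation becomes $\nabla_yS=-e^{-\theta J}\bigl(\sin\theta\,\nabla_yJ+(1-\cos\theta)\nabla_y(J^2)\bigr)S$. Differentiate the first equation in $(s,\zeta)$, and use the result to express $\nabla_yJ$. For $\mathbf v=(X,X_s,X_\zeta,S)$ we obtain a system
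\[
\partial_y\mathbf v=\sum_jA_j(y/\eps,\mathbf v)\,\partial_j\mathbf v+A_0(y/\eps,\mathbf v).
\]
Here $\partial_j$ runs over the $(s,\zeta)$ derivatives, and the coefficients are trigonometric polynomials in $\theta$, holomorphic in $\mathbf v$. The initial data do not depend on $\eps$.

We use the Cauchy--Kovalevskaya theorem in the form of \cite{Nir,Nis}. For such a system, with coefficients continuous in $y$, it gives a solution for $|y|<r$ that is holomorphic and bounded on a polydisc in $(s,\zeta)$. The number $r$, the polydisc and the bound depend only on the domains of holomorphy and the suprema of the coefficients and data. They are therefore independent of $\eps$.

The solution $\mathbf v_\eps$ is real, and its second and third components remain the derivatives of the first, so it solves \eqref{eq:CK}. By Cauchy's estimates and the system, its derivatives of order $m\ge1$ are $O(\eps^{1-m})$, and the same holds for each of its $(s,\zeta)$ derivatives. A subsequence converges to a smooth solution $\mathbf v_0$ of the system averaged over $\theta$. Moreover, $\mathbf v_\eps(z_\eps+\eps\hat z)\to\mathbf v_0(z_0)$ in $C^\infty_{\rm loc}$ whenever $z_\eps\to z_0$.

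Since $J$ is skew, $|T|=1$. Put $\xi_\eps^\sharp=e^{s/\eps}T$ and $\vartheta=\xi_\eps\cdot dX$. By \eqref{eq:CK},
\[
d\vartheta(\partial_y,\partial_j)=\eps^{-1}e^{s/\eps}\bigl(\langle JT,X_j\rangle-(\partial_js)\langle JT,X_s\rangle\bigr)=0 .
\]
Hence $d\vartheta$ is independent of $y$. As $\vartheta$ restricts to zero on $\{y=0\}$, we get $d\vartheta=0$, which proves (W1).

The identity $d\vartheta(\partial_s,\partial_\zeta)=0$ gives $\langle T,X_\zeta\rangle=O(\eps)$. So $S\in\Pi$ in the limit, and the averaged equation for $X=X_0$ is
\[
X_y=-\tfrac12JX_s .
\]
Thus $X_0$ is a diffeomorphism on a small cube. The projection $E$ of $X_s$ to $\Pi$ is orthogonal to $X_y$ and $X_\zeta$, so it is a positive multiple of $\nabla\phi$. The limit in (W3) has partial derivatives $X_s$, $\langle JT,X_s\rangle T$ and $X_\zeta$, with $X_s,X_\zeta,J$ frozen and $T$ rotating in $\Pi$. Send $E$ to $e_1$ and $-JE$ to $e_2$, shift $\theta$, and absorb $(X_s-E)t$ into $\zeta$. The result is \eqref{eq:model}, so (W3) holds.

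It remains to compute the surface $\{\phi=0\}$. On $y=0$, the vector $X_y$ is normal to $\{x_2=0\}$ and equals $\frac12(1-2Ks)e_2$ up to quadratic terms. At the origin we therefore have $X_{y\zeta}=0$ and $X_{ys}=-Ke_2$. Since $\partial_yJ$ is skew there, $X_{yy}\cdot e_1=-\frac12JX_{ys}\cdot e_1=K/2$. Thus $\{\phi=0\}$ is the graph $x_1=K(x_2^2+\dots+x_n^2)+O(|x|^3)$. It suffices to take $K$ large and then shrink the cube.
\end{proof}

We next describe a normal form near crests and troughs. On $T^*\R^n$ consider the $n$-form
\[
\Theta=d\bigl(\tfrac12|\xi|_g^2\bigr)\wedge\iota_{\xi^\sharp}dx .
\]
Its restriction to the graph of $du$ is $\Dinfty u\,dx$. Suppose that $g$ is close to the Euclidean metric, that a $C^4$ map $(X,\xi)$ is $C^2$ close to \eqref{eq:model}, and that $\xi\cdot dX=d\mathsf U$. Near a crest or trough, the functions $\bar x=(x_1,x_3,\dots,x_n)$ and $p=\xi_2$ are coordinates on a box of fixed size in the parameter space. Write $X_2=Y(\bar x,p)$ and define
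\[
\cG(x,p)=\mathsf U(\bar x,p)+p\bigl(x_2-Y(\bar x,p)\bigr).
\]
Then $\cG_p=x_2-Y$ and $d_x\cG=\xi$. At $x=X$, put $\alpha=\Dinfty\cG(\cdot,p)$ and $\beta=\langle d_x\cG,d_x\cG_p\rangle$. In the variables $(x,p)$ we have $\Theta=\alpha\,dx+\beta\,dp\wedge\iota_{\xi^\sharp}dx$, and so
\begin{equation}\label{eq:normal}
(X,\xi)^*\Theta=(\alpha Y_p+\beta^2)\,\omega,\qquad\omega=dx_1\wedge dp\wedge dx_3\wedge\dots\wedge dx_n .
\end{equation}
For the model, at a crest or trough,
\begin{equation}\label{eq:ridge}
\alpha=e^{3t}\cos\theta,\qquad\beta=0,\qquad\beta_p=1,\qquad\omega=-e^t\cos\theta\,dt\wedge d\theta\wedge d\zeta .
\end{equation}
The model function $Y$ is strictly decreasing in $p$ near a crest and strictly increasing near a trough.

\begin{lemma}[Exponential solutions]\label{lem:U}
Consider a Wolff family and an open set $Q\Subset X_0(B)$. For small $\eps$ there is a $C^1$ solution $U_\eps$ in a fixed neighborhood of $\ol Q$ with $dU_\eps\circ X_\eps=\xi_\eps$. Uniformly near $\ol Q$,
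\begin{gather}
\eps\log|\nabla U_\eps|\to\phi,\qquad\Bigl|\log\frac{|\nabla U_\eps(x)|}{|\nabla U_\eps(x')|}\Bigr|\le C\Bigl(1+\frac{d(x,x')}\eps\Bigr),\label{eq:U1}\\
|U_\eps(x)|\le C\eps|\nabla U_\eps(x)|,\qquad\osc_{B(x,\eps)}U_\eps\ge c\,\eps|\nabla U_\eps(x)| .\label{eq:U2}
\end{gather}
\end{lemma}

\begin{proof}
We first argue locally, after rescaling as in (W3). By (W1), the pullback of $\Theta$ is annihilated by $\partial_y$, so it is zero. Away from crests and troughs, the rescaled map is a local diffeomorphism and defines a classical solution.

Near a crest, \eqref{eq:normal} gives $Y_p=-\beta^2/\alpha$. Since $\alpha>0$ and $\beta_p>0$, the function $Y$ is strictly decreasing in $p$. The map is therefore injective on the box. It defines the $C^1$ function $U=\min_p\cG(\cdot,p)$, which is a classical solution where $\beta\ne0$.

Consider a point $(x^0,p_0)$ with $\beta=0$. The functions $\cG(x,p_0-K(x_2-x_2^0))$ touch $U$ from above at $x^0$ and have second derivative $-2K$ in $x_2$ there. As $K$ is arbitrary, no $C^2$ function touches $U$ from below. If $\varphi$ touches $U$ from above, then $\varphi\ge\cG(\cdot,p_0)$ on the hypersurface $x_2=Y(\bar x,p_0)$, and the two differentials agree at $x^0$. The vector $\xi^\sharp$ is tangent to this hypersurface because $\beta=0$. Hence $\Dinfty\varphi(x^0)\ge\alpha>0$, and $U$ is a viscosity solution. Troughs are treated by changing signs.

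Now fix a closed cube $B'\subset B$ with $\ol Q\subset X_0(\Int B')$. For any fixed $R$, apply (W3) along a segment in steps of length $R\eps$. For small $\eps$ this gives
\[
|(X_\eps-X_0)(z)-(X_\eps-X_0)(z')|\le C(\eps+|z-z'|/R),\qquad z,z'\in B',
\]
with $C$ independent of $R$. Taking $R$ large, we obtain
\begin{equation}\label{eq:coarse}
|z-z'|\le C\bigl(\eps+|X_\eps(z)-X_\eps(z')|\bigr).
\end{equation}
If $X_\eps(z_\eps)=X_\eps(z_\eps')$ along a sequence, then $|z_\eps-z_\eps'|=O(\eps)$. Injectivity of the model improves this to $o(\eps)$, and local injectivity then gives $z_\eps=z_\eps'$. So $X_\eps$ is injective on $B'$ for small $\eps$. By (W2) and degree theory, its image contains a fixed neighborhood of $\ol Q$.

Define $U_\eps\circ X_\eps$ as the primitive of $\xi_\eps\cdot dX_\eps$ that vanishes at a point of $B'$ with smallest $s$. Since $|\nabla U_\eps|\circ X_\eps=e^{s/\eps}$, (W2) and \eqref{eq:coarse} give \eqref{eq:U1}. By (W3), $dX_\eps$ is bounded. Integrating along the lowest face of $B'$ and then in $s$ gives the first bound in \eqref{eq:U2}. The second follows from (W3) by compactness.
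\end{proof}

The next proof is a version of Evans's perturbed test function method \cite{Ev}, carried out in the cotangent bundle.

\begin{proposition}[Transport of mean values]\label{prop:transport}
Let $m$ be smooth near $\ol Q$, with $\langle\nabla m,\nabla\phi\rangle=0$. Let $D_\eps\subset Q$ be open sets with $\inf_{D_\eps}|\nabla U_\eps|\to\infty$, and let $V_\eps$ be the solution in $D_\eps$ with boundary values $U_\eps+m$. Then $\sup_{D_\eps}|V_\eps-U_\eps-m|\to0$.
\end{proposition}

\begin{proof}
Since $(X_\eps,-\xi_\eps)$ is also a Wolff family, it suffices to prove the upper bound. Suppose that $\max(V_\eps-U_\eps-m)\ge3\delta>0$ along a sequence. Put $\psi=m-\kappa\phi$, where $\kappa>0$ and $\kappa|\phi|\le\delta$ on $Q$. The maximum of $V_\eps-U_\eps-\psi$ exceeds its boundary values by at least $\delta$. Let it be attained at $x_\eps$.

Rescale about $x_\eps$ as in (W3), dividing values by $\eps|\nabla U_\eps(x_\eps)|$ and subtracting constants. Along a subsequence we obtain metrics $g_k$ tending to the Euclidean one, maps $(X_k,\xi_k)$ tending to \eqref{eq:model}, the corresponding solutions $U_k$, and solutions $V_k$ in sets $D_k$. There are also numbers $\eta_k\downarrow0$, a point $x_*=X^W(z_*)$, and an affine function $\ell$ with $\ell(x_*)=0$ and $\partial_1\ell<0$. They satisfy, locally uniformly,
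\begin{equation}\label{eq:blow}
V_k-U_k\le\eta_k(\ell+o(1)),\qquad V_k(x_*)=U_k(x_*),\qquad\frac{V_k-U_k}{\eta_k}\to-\infty\ \text{ on }\partial D_k .
\end{equation}

The function $\ell\circ X^W$ is the sum of a bounded function and a linear function $\ell_0$ of $z=(t,\theta,\zeta)$ with $\partial_t\ell_0<0$. For small $\kappa'>0$, the function $w=\ell_0+\kappa'(1+|z|^2)^{1/2}$ satisfies
\[
w_t+w_{\theta\theta}<0,\qquad\ell\circ X^W-w\to-\infty\quad\text{as }|z|\to\infty .
\]
Choose a closed ball $\mathcal B$ about $z_*$ on whose boundary $\ell\circ X^W-w<-w(z_*)-1$. Choose $H\in C_c^\infty(T^*\R^n)$ with $H(X^W,\xi^W)=w$ on $\mathcal B$. Move $(X_k,\xi_k,U_k\circ X_k)$ for time $\eta_k$ by the flow
\[
\dot x=-H_\xi,\qquad\dot\xi=H_x,\qquad\dot{\mathsf U}=H-\xi\cdot H_\xi ,
\]
and call the result $(\tilde X_k,\tilde\xi_k,\tilde{\mathsf U}_k)$. The flow preserves $d\mathsf U-\xi\cdot dx$, so $d\tilde{\mathsf U}_k=\tilde\xi_k\cdot d\tilde X_k$. Since $dU_k$ converges locally uniformly, on $\mathcal B$ we have
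\begin{equation}\label{eq:shift}
\tilde{\mathsf U}_k-U_k\circ\tilde X_k=\eta_k(w+o(1)).
\end{equation}

Where $\sin\theta\ne0$, the linearization of $\Dinfty$ at the model is $(\xi^W\cdot\nabla)^2+e^{2t}\nabla t\cdot\nabla$. From \eqref{eq:model},
\[
\xi^W\cdot\nabla=-\frac{e^t}{\sin\theta}\partial_\theta,\qquad\nabla t\cdot\nabla=\frac{\partial_t+\cot\theta\,\partial_\theta}{\sin^2\theta}.
\]
The linearization is thus $e^{2t}(\partial_t+\partial_\theta^2)/\sin^2\theta$. Multiplying by the Jacobian, we see that the Lie derivative of $\Theta$ along the flow pulls back to $e^{2t}(w_t+w_{\theta\theta})\,dz$ on the model. By continuity this also holds where $\sin\theta=0$. Since $(X_k,\xi_k)^*\Theta=0$ exactly for the metric $g_k$, it follows that
\begin{equation}\label{eq:neg}
(\tilde X_k,\tilde\xi_k)^*\Theta=\eta_k\bigl(e^{2t}(w_t+w_{\theta\theta})+o(1)\bigr)\,dz<0\quad\text{on }\mathcal B .
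\end{equation}

Let $c_k$ be the maximum of $V_k\circ\tilde X_k-\tilde{\mathsf U}_k$ on $\mathcal B\cap\tilde X_k^{-1}(\ol{D_k})$, attained at $z_k$. By degree theory there are points tending to $z_*$ that $\tilde X_k$ maps to $x_*$. Hence $c_k\ge-\eta_k(w(z_*)+o(1))$. By \eqref{eq:blow} and \eqref{eq:shift}, the points $z_k$ stay away from $\partial\mathcal B$, and $x_k=\tilde X_k(z_k)\in D_k$. We may assume that $z_k\to z_\infty$.

Suppose that $z_\infty$ is not a crest. Then $\det d\tilde X_k(z_k)>0$ for large $k$. This is clear if $\sin\theta\ne0$ at $z_\infty$. At a trough, \eqref{eq:normal}, \eqref{eq:ridge} and \eqref{eq:neg} give $\alpha Y_p+\beta^2<0$ and $\alpha<0$, so that $Y_p>0$. Thus $\tilde{\mathsf U}_k\circ\tilde X_k^{-1}+c_k$ is a $C^2$ function touching $V_k$ from above at $x_k$. By \eqref{eq:neg} its infinity Laplacian is negative, which is impossible.

Suppose that $z_\infty$ is a crest, and let $\cG$ be the function associated with $(\tilde X_k,\tilde\xi_k,\tilde{\mathsf U}_k)$. Now $\alpha Y_p+\beta^2>0$. For $x$ near $x_k$, the derivative $\cG_p=x_2-Y$ is negative at the left end of the fixed $p$-interval and positive at the right end. The minimum of $\cG(x,\cdot)$ is therefore attained at a critical point, which is a preimage of $x$ under $\tilde X_k$. Hence $V_k(x)\le\cG(x,p)+c_k$ for all $p$ in the interval.

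It follows that $\cG(x,p(x))+c_k$ touches $V_k$ from above at $x_k$, for every smooth function $p(x)$ whose value at $x_k$ is the $p$-coordinate of $z_k$. Its infinity Laplacian at $x_k$ is $\alpha+2K\beta-K^2Y_p$, where $K=\langle dp,\tilde\xi_k\rangle$ is arbitrary. Since $\beta^2+\alpha Y_p>0$, this is negative for some $K$, again a contradiction.
\end{proof}

\section{Removal of singularities and Runge approximation}\label{sec:runge}

Let $\phi$ be the phase of a Wolff family. Choose coordinates $(\phi,x')$ with $x'$ constant along the gradient lines of $\phi$, and a box $Q=\{|\phi|<r,\ |x'|<r\}\Subset X_0(B)$.

\begin{lemma}[Moving singularities behind a front]\label{lem:lens}
Let $|c|<r$. Let $v\in C(N)$ be a solution outside a finite set $E$ disjoint from $\ol Q\cap\{\phi=c\}$. Let $K$ be a closed neighborhood of $\partial Q\cap\{\phi\ge c\}$. Then, on $N\setminus(Q\cup K)$, $v$ is a uniform limit of functions in $C(N)$ that are solutions outside $K\cup\bigl(E\setminus(Q\cap\{\phi>c\})\bigr)$.
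\end{lemma}

\begin{proof}
Replacing $s$ by $s-c$ and $\xi_\eps$ by $e^{-c/\eps}\xi_\eps$, we may assume that $c=0$. Fix a small $\delta>0$. Choose a smooth function $m(x')$ and $\rho>0$ such that $|m-v|\le\delta$ on $\ol Q\cap\{|\phi|\le\rho\}$, this set misses $E$, and $\partial Q\cap\{\phi\ge-\rho\}\subset\Int K$.

Put $D=Q\cap\{\phi>-\rho\}$. Let $w^\pm$ be the solutions in $D$ with boundary values $U_\eps+m\pm\chi(\phi)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi(-\rho)=1$, and $\chi=0$ on $[-\rho/2,\infty)$. By comparison, $w^-\le w^+$ and $w^\pm-U_\eps$ is bounded independently of $\eps$. Let $V_\eps$ be given by Proposition~\ref{prop:transport} for
\[
D_\eps=Q\cap\{|\nabla U_\eps|>\eps^{-1/2}\}.
\]

On $\partial D_\eps$, the functions $w^\pm$ and $V_\eps$ differ only where $|\nabla U_\eps|=\eps^{-1/2}$. Put $R_\eps=c_1\eps\log(1/\eps)$ with $c_1$ small. By \eqref{eq:U1} and \eqref{eq:U2}, within distance $R_\eps$ of such a point we have $|\nabla U_\eps|\le\eps^{-3/4}$ and $|U_\eps|\le1$. Apply \eqref{eq:lip} to $w^\pm$ in $D$ and to $V_\eps$ in $D_\eps$. It shows that Lemma~\ref{lem:dec} holds in $D_\eps$ with $\lambda=C/R_\eps=o(1/\eps)$.

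Let $x\in\ol Q$ satisfy $|\nabla U_\eps(x)|=\delta/\eps$. Within distance $C\eps$ of $x$ there is a ball of radius $\eps$ contained in $Q$. All points of $Q$ at distance $O(\eps)$ from $x$ lie in $D_\eps$. By \eqref{eq:U2} and Proposition~\ref{prop:transport}, the oscillation of $V_\eps$ on this ball is bounded below independently of $\eps$. The ball therefore meets $\cS_\lambda(V_\eps)$. As $Q$ is convex in coordinates, Lemma~\ref{lem:dec} gives $|w^\pm-V_\eps|(x)\le C\lambda\eps\to0$. Since $|U_\eps(x)|\le C\delta$, we conclude that for small $\eps$
\begin{equation}\label{eq:front}
|w^\pm-v|<C_0\delta\quad\text{on }\ol Q\cap\{|\nabla U_\eps|=\delta/\eps\},
\end{equation}
where $C_0$ does not depend on $\delta$.

Let $D'=D\cap\{|\nabla U_\eps|<\delta/\eps\}$. We may assume that $|U_\eps+m-v|<C_0\delta<1/2$ on $\ol{D'}$. Comparison in $D'$ gives $w^+\ge v-C_0\delta$ and $w^-\le v+C_0\delta$ there. Define
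\[
\ol u=\begin{cases}w^+&\text{in }D\setminus D',\\ \min(w^+,v+C_0\delta)&\text{in }D',\\ v+C_0\delta&\text{outside }D.\end{cases}
\]
By \eqref{eq:front}, $\ol u=w^+$ near the first interface. Near the face $\{\phi=-\rho\}$ we have $w^+>v+C_0\delta$, so $\ol u=v+C_0\delta$. Thus $\ol u$ is a supersolution in $G=N\setminus(K\cup(E\setminus D))$, continuous on $\ol G$. In the same way, $w^-$ and $v-C_0\delta$ give a subsolution $\underline u\le\ol u$. The solution in $G$ with boundary values $\ol u$ lies between $\underline u$ and $\ol u$. Extend it continuously to $N$, and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:R}]
We use the following observation several times. Let $v$ be a solution outside a closed set $E$, and let $h$ be smooth with $|h-v|\le\delta$. Let $E'\subset E$ be closed and sufficiently dense. The solution outside $E'$ with values $h$ on $E'$ has the Lipschitz bound of $h$. It is therefore within $3\delta$ of $v$ on $E$, and hence everywhere.

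(i), (ii). In case (ii), choose $N$ so that $g$ is analytic near $M$. Let $O$ and $v$ be as in Definition~\ref{def:R}. By the observation, we may assume that $v$ is a solution on $N$ outside a finite subset of $O\cup\partial M$. Choose an open set $\tilde O\subset N$ with $\tilde O\cap M=O$, on which $g$ is analytic in case (ii). For closed $E\subset N$, let $\cH(E)$ be the closure in $C(M\setminus O)$ of the functions in $C(N)$ that are solutions outside $E$.

Each singular point $p\in O$ can be joined in $\tilde O$ to a point outside $M$. So there is a smooth isotopy of closed balls $A_t\subset\tilde O$, $0\le t\le1$, with $p\in A_0$ and $A_1\cap M=\emptyset$. It suffices to show that $\cH(E\cup A_t)$ is locally constant in $t$ for every closed $E$. The singular points can then be moved out of $M$ one at a time.

Fix $t_0$ and $x_0\in\partial A_{t_0}$. Take the Wolff family of Proposition~\ref{prop:exist} and a small box $Q\subset\tilde O$ centered at $x_0$. For some $s_0>0$, the set $\partial Q\cap\{\phi\ge-2s_0\}$ has a closed neighborhood $K\subset\Int A_{t_0}$. Put $\mathcal L=Q\cap\{\phi>-s_0\}$. Approximate by finite singular sets, and apply Lemma~\ref{lem:lens} with a level $c\in(-2s_0,-s_0)$ that avoids them. This gives
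\[
\cH(E')\subset\cH\bigl((E'\setminus\mathcal L)\cup K\bigr)\quad\text{for every closed }E' .
\]
Finitely many such sets $\mathcal L_i$ cover $\partial A_{t_0}$. For $t,t'$ close to $t_0$, both $A_t\setminus\bigcup\mathcal L_i$ and $\bigcup K_i$ lie in $A_{t'}$. Applying the inclusions in succession, we get $\cH(E\cup A_t)\subset\cH(E\cup A_{t'})$.

(iii) Fix a countable basis of connected open sets of $M$, and a countable family of smooth functions dense in $C(M)$. Let $O'$ be an accessible finite union of basis sets, let $h$ be in the family, and let $k\in\mathbb N$. Consider the metrics that admit a solution $u$ in $M^\circ$ with
\[
|u-h|<1/k\quad\text{on }\Fr O'\cup(\partial M\setminus O').
\]
They form an open set, by continuous dependence on the metric. This set is dense by (ii), since the double of $M$ has an analytic structure and analytic metrics are dense.

Let $g$ lie in all these sets, and let $O$, $v$ and $\delta$ be given. Choose $h$ with $|h-v|\le\delta$, and $O'\subset O$ sufficiently dense in $O$. By the observation, the solution in $M^\circ\setminus\ol{O'}$ with values $h$ elsewhere is within $3\delta$ of $v$. By comparison, it is within $1/k$ of $u$ on $M\setminus O'$. So $g$ has the Runge property.
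\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entire}]
Extend $v$ continuously, and take closed balls $M_j$ exhausting $\R^n$, with $K\subset M_1^\circ$ and $M_j\subset M_{j+1}^\circ$. Apply Theorem~\ref{thm:R}(ii) in $M_1$ with $O=M_1\setminus K$. Then apply it successively in $M_{j+1}$ with $O=M_{j+1}\setminus M_j$, with summable errors, and pass to the limit.
\end{proof}

\begin{remark}[Steep approximations]\label{rem:steep}
If the Runge property holds, the sequence in Definition~\ref{def:R} can be chosen steep in $O\cap M^\circ$. Take disjoint finite sets $P_k,P_k'\subset O\cap M^\circ$, each $1/k$-dense in $O$. Change $v$ inside $O$ so that it equals $0$ on $P_k$ and $k$ on $P_k'$. Then apply the property to $O\setminus(P_k\cup P_k')$, which is accessible because $n\ge2$.
\end{remark}

\section{Walls and the local determination of the metric}\label{sec:local}

From now on, $(M_1,g_1)$ has the Runge property. We formulate the local result so that it applies both at $\Gamma$ and at an interior surface.

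Let $O\subset M_1$ be accessible, let $G_1=M_1^\circ\setminus\ol O$, and let $G_2\subset M_2^\circ$ be open. Suppose that both ambient manifolds have coordinates $(y,r)$ near the set $\{|y|\le4R,\ 0\le r\le R\}$, in which
\[
G_j=\{r>0\},\qquad g_j=dr^2+\gamma_j(y,r),\qquad C_0^{-1}I\le\gamma_j\le C_0I .
\]
Put $\Sigma=\{|y|<4R,\ r=0\}$. We assume either that $O=\emptyset$, so that $\Sigma\subset\partial M_1$, or that $\Sigma\subset M_1^\circ$ and $O=\{r<0\}$ in these coordinates. In this section, $u_j^f$ denotes the solution in $G_j$ with boundary values $f\in C_c^\infty(\Sigma)$, extended by zero.

\begin{proposition}[Local determination]\label{prop:local}
Suppose that $\partial_ru_1^f=\partial_ru_2^f$ on $\Sigma$ for every $f\in C_c^\infty(\Sigma)$. Then $\gamma_1=\gamma_2$ for $|y|<R$ and $0\le r<cR$, where $c>0$ depends only on $C_0$ and $n$.
\end{proposition}

\begin{proof}
Fix $0<\rho<cR$, and put
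\[
Q=\{|y|<3R,\ 0<r<\rho\},\qquad Q'=\{|y|<2R,\ 0\le r<\rho\}.
\]

\emph{Step 1: a wall in $G_1$.} Let $W=\{|y|<4R,\ 0\le r<R\}\setminus\ol Q$. The set $O\cup W$ is accessible. Apply Remark~\ref{rem:steep} to it with $v=0$, and change the traces on $\partial G_1$ by $o(1)$. We obtain $f_k\in C_c^\infty(\Sigma\cap W)$ such that $u_1^{f_k}$ is steep in $W\cap G_1$ and tends to zero uniformly on $\ol Q$.

For $b\in C_c^\infty(\{|y|<3R\})$, let $v_1^b$ be the solution in $Q$ equal to $b$ on the base and to zero on the rest of $\partial Q$. By Corollary~\ref{cor:wall} and comparison, $u_1^{f_k+b}\to v_1^b$ uniformly on $\ol Q$. Write $u_k=u_2^{f_k}$ and $u_{k,b}=u_2^{f_k+b}$. The hypothesis and Lemma~\ref{lem:bdry}(ii) give
\begin{equation}\label{eq:slopes}
\partial_ru_{k,b}\to\partial_rv_1^b\quad\text{locally uniformly on }\{|y|<3R,\ r=0\}.
\end{equation}

\emph{Step 2: there is no wall in $G_2$ at depth less than $\rho$.} Choose a smooth function $0\le\beta\le1$ with $\beta=0$ for $|y|\le2R$, $\beta=1$ for $|y|\ge5R/2$, and $|d\beta|^2\le C\beta/R^2$. Put $b_0=\rho(1-\beta)$. We use cones for an extension of $g_1|_{\ol Q}$ of the form $dr^2+\gamma$, with comparable bounds. For small $c$, the boundary values of $v_1^{b_0}$ are $1$-Lipschitz, so $v_1^{b_0}=\rho-r$ in $Q'$. Cones with vertex in $\supp b_0$ give $|\nabla v_1^{b_0}|\le\max(1-\beta,Cc)$ on that set. Hence, for small $c$,
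\[
(\partial_rv_1^{b_0})^2+|db_0|_{\gamma_2}^2\le\max(1-\beta,C^2c^2)+Cc^2\beta\le1\quad\text{on }\supp b_0 .
\]

Let $0<\tau<\lambda$. By \eqref{eq:slopes} and Lemma~\ref{lem:bdry}(i), for large $k$ Lemma~\ref{lem:dec} applies with this $\lambda$ to any two of $u_k$, $u_{k,\tau b_0}$ and $u_{k,-\tau b_0}$. The difference $u_{k,\tau b_0}-u_{k,-\tau b_0}$ thus vanishes on $\cS_\lambda(u_k)$ and has gradient at most $2\lambda$. It equals $2\tau\rho$ on the base of $Q'$, so it is positive for $|y|<2R$ and $r<\tau\rho/\lambda$. Hence $|\nabla u_k|\le\lambda$ almost everywhere in that region. Taking $\lambda$ small and $\tau/\lambda$ close to one, we obtain
\begin{equation}\label{eq:zero}
u_k\to0\quad\text{in }W^{1,\infty}_{\rm loc}(Q').
\end{equation}

\emph{Step 3: there is a wall in $G_2$ at depth $\rho$.} Let $|y_0|<2R$. We claim that no subsequence of $\nabla u_k$ is bounded near $(y_0,\rho)$. Otherwise, by \eqref{eq:zero}, a subsequence satisfies $|\nabla u_k|\le C_1$ on a tube $\{|y-y_0|\le\delta,\ 0\le r\le\rho+\delta\}$.

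Take $\tau>C_1$. By Lemma~\ref{lem:dec}, $|\nabla u_{k,\tau b_0}|\le\tau+o(1)$ on the tube. So a subsequence converges there to a solution $v\ge\tau(\rho-r)$. Since $u_{k,\tau b_0}\ge u_k$, we have $v(y_0,\rho+\delta)\ge-C_1\delta>-\tau\delta$. Lemma~\ref{lem:ray} gives $\partial_rv(y_0,0)>-\tau$. But \eqref{eq:slopes} and Lemma~\ref{lem:bdry}(ii) give $\partial_rv(y_0,0)=-\tau$. This proves the claim.

For any $b$, \eqref{eq:slopes} shows that Lemma~\ref{lem:dec} applies to $u_k$ and $u_{k,b}$ with some fixed $\lambda$. The differences $u_{k,b}-u_k$ are uniformly Lipschitz and vanish on $\cS_\lambda(u_k)$. A subsequence converges on $\ol{Q'}$ to a function $v_2^b$. By \eqref{eq:zero} it is a solution, and by the claim it vanishes on $\{r=\rho\}$. For $b=b_0$, every such limit is $1$-Lipschitz by Step 2, and hence equals $\rho-r$. Therefore, on $\ol{Q'}$ and for $j=1,2$,
\begin{equation}\label{eq:slab}
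v_j^b|_{r=0}=b,\qquad v_j^b|_{r=\rho}=0,\qquad|v_j^b-(\rho-r)|\le\|b-b_0\|_\infty .
\end{equation}
By \eqref{eq:slopes}, $\partial_rv_1^b=\partial_rv_2^b$ on the base of $Q'$.

\emph{Step 4: the second-order expansion.} For either metric,
\begin{multline*}
\Dinfty(\rho-r+\eta w_1+\eta^2w_2)=\eta\,\partial_r^2w_1\\+\eta^2\Bigl(\partial_r^2w_2-\tfrac12\partial_r|\nabla w_1|^2-\langle\nabla w_1,\nabla\partial_rw_1\rangle\Bigr)+O(\eta^3).
\end{multline*}
Take $b=b_0+\eta\rho\varphi$, with $\varphi\in C_c^\infty(\{|y|<3R\})$ and $\eta>0$ small. Choose a smooth $\ell(y)\ge0$ that vanishes for $|y|\le R$ and exceeds $2\rho\|\varphi\|_\infty+1$ for $|y|=2R$. Put $w_1^\pm=(\rho-r)\varphi\pm\ell$. Let $w_2^\pm$ vanish at $r=0$ and $r=\rho$ and cancel the coefficient of $\eta^2$.

For large $A$ and small $\eta$, the functions
\[
\rho-r+\eta w_1^\pm+\eta^2w_2^\pm\pm A\eta^3r(\rho-r)
\]
are a strict supersolution and a strict subsolution. By \eqref{eq:slab} they enclose $v_j^b$ on the boundary of the cylinder $\ol{Q'}$, and hence inside. For $|y|<R$ the functions $w_2^\pm$ coincide, and their common value $w_2$ satisfies
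\[
\partial_rv_j^b(y,0)=-1-\eta\varphi(y)+\eta^2\partial_rw_2(y,0)+O(\eta^3).
\]
Fix such a $y$, and put $e_j(r)=|d\varphi(y)|^2_{\gamma_j(y,r)}$. Then
\[
\partial_r^2w_2=\tfrac12\partial_r\bigl((\rho-r)^2e_j\bigr)-(\rho-r)e_j .
\]
Multiplying by $\rho-r$ and integrating by parts gives
\[
2\rho\,\partial_rw_2(y,0)=\rho^3e_j(0)+\int_0^\rho(\rho-r)^2e_j(r)\,dr .
\]
The right-hand side is thus independent of $j$ for every $\rho<cR$. Differentiating three times in $\rho$, we find that $e=e_1-e_2$ satisfies $6e(0)+2e(\rho)=0$. Letting $\rho\to0$ gives $e(0)=0$, and so $e\equiv0$. Since $d\varphi(y)$ is arbitrary, $\gamma_1=\gamma_2$.
\end{proof}

\section{Propagation of the measurements and uniqueness}\label{sec:global}

Assume the hypotheses of Theorem~\ref{thm:main}. A \emph{common region} is a pair $(\Omega,F)$, where $\Omega\subset M_1$ is accessible, $\Omega\cap\partial M_1=\Gamma$, and $F$ is a Riemannian isometry of $\Omega$ onto a relatively open subset of $M_2$ with $F|_\Gamma=\mathrm{Id}$. We identify $\Omega$ with $F(\Omega)$.

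For an accessible set $O\Subset\Omega$ and $h\in C_c^\infty(\Omega)$, let $v_j=v_j[O,h]$ be the solution in $M_j^\circ\setminus\ol O$ that equals $h$ on $\ol O\cup\partial M_j$. Its Lipschitz constant is controlled by that of $h$, independently of $O$.

\begin{lemma}[Common walls]\label{lem:common}
We have $\partial_\nu v_1=\partial_\nu v_2$ on $\Gamma\setminus\ol O$.
\end{lemma}

\begin{proof}
Apply Remark~\ref{rem:steep} to $v_1$, and change the traces by $o(1)$. This gives $f_k\in C_c^\infty(\Gamma)$, equal to $h$ outside $O$, such that $u_1^{f_k}$ is steep in $O\cap M_1^\circ$ and tends to $v_1$ on $M_1\setminus O$. By Lemma~\ref{lem:bdry}(ii), it suffices to show that $u_2^{f_k}\to v_2$ uniformly on $M_2\setminus O$.

Choose $O\Subset O'\Subset\Omega$ and a smooth $0\le\chi\le1$ that vanishes near $\ol O$ and equals one near $\Fr O'$. Fix $\delta>0$. Let $w_k$ be the solution in $O'\setminus\Gamma$ with values $f_k+\delta\chi$ on $\Gamma$ and $v_2+\delta$ on $\Fr O'$. By \eqref{eq:lip}, the $u_1^{f_k}$ are uniformly Lipschitz away from $\ol O$. Corollary~\ref{cor:wall} therefore gives $w_k-u_1^{f_k}\to0$ on $\ol O$.

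For large $k$ we thus have $w_k\le v_2+\delta$ on $\Fr O$, and by comparison on $O'\setminus O$. Hence the function equal to $w_k$ in $O'$ and to $v_2+\delta$ elsewhere is a supersolution in $M_2^\circ$. Its boundary values are at least $f_k$, so $u_2^{f_k}\le v_2+\delta$ on $M_2\setminus O$. The lower bound is proved in the same way.
\end{proof}

\begin{proposition}[Interior measurements]\label{prop:transfer}
Let $y\in\Fr O$ be an interior point of $M_1$, and suppose that $O=\{x_n<0\}$ in smooth coordinates centered at $y$. Then $dv_1(y)=dv_2(y)$, where the differentials are taken from the side $x_n>0$.
\end{proposition}

\begin{proof}
We may assume that $g(y)$ is Euclidean. Write $dv_j(y)=(\xi',a_j)$, and suppose that $a_1\ne a_2$. Lemma~\ref{lem:common} is symmetric in the indices. After changing the sign of $h$ and relabelling, we may thus assume that $a_1>\max(a_2,0)$.

\emph{Step 1: $h$ equals a constant $c$ on $\Fr O$ near $y$.} Choose $a',a''$ with $a_1>a'>a''>\max(a_2,0)$. By Lemma~\ref{lem:bdry}(ii), the quotients $(v_j-c)/x_n$ are continuous up to $\{x_n=0\}$ near $y$. Fix a small half-ball $B^+\subset\Omega$ at $y$, on whose closure the first quotient exceeds $a'$ and the second is less than $a''$.

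Join $y$ to a point $y'\in O\cap\Gamma$ by a smooth embedded arc through $O\setminus\Gamma$, transversal at both ends. We can change $h$, without changing $v_j$ outside $O$, so that $h=c$ near the arc. Let $T_\delta$ be a closed tube of width $\delta$ about the arc, with one end in $\Fr O$ and the other in $\Gamma$. The set $O\setminus T_\delta$ is accessible, because one can reach $\Gamma$ along the outside of the tube.

Put $v_j^\delta=v_j[O\setminus T_\delta,h]$. The Lipschitz bound gives $|v_j^\delta-c|\le C\delta$ on $T_\delta$, so $v_j^\delta\to v_j$ uniformly outside $O$. Apply Lemma~\ref{lem:bdry}(ii) along the rim of $B^+$. For small $\delta$ we get
\[
v_1^\delta-c\ge a'x_n,\qquad v_2^\delta-c\le a''x_n
\]
on the hemisphere bounding $B^+$. Let $\Psi$ be the solution in the interior of $B^+\cup T_\delta$ that equals $x_n$ on the hemisphere and zero on the rest of the boundary. By comparison, $v_1^\delta-c\ge a'\Psi$ and $v_2^\delta-c\le a''\Psi$. Hopf's lemma gives $\partial_\nu\Psi(y')<0$. Hence $\partial_\nu v_1^\delta(y')\ne\partial_\nu v_2^\delta(y')$, contrary to Lemma~\ref{lem:common}.

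\emph{Step 2: the general case.} Choose $a$ with $a_1>a>\max(a_2,0)$, and put $\xi=(\xi',a)$. Consider the oblique cylinder
\[
K=\{x:\ x_n\le0,\ \xi\cdot x\ge-1,\ \operatorname{dist}(x,\R\xi)\le\kappa\},
\]
with $\kappa$ so small that its bottom $\{\xi\cdot x=-1\}$ lies in $\{x_n<0\}$. Let $\chi\in C_c^\infty(\R^n)$ equal one near $K$. For small $r>0$, put
\[
h_r=h+\chi(x/r)\bigl(h(y)+\xi\cdot x-h\bigr),\qquad v_{j,r}=v_j[O\setminus rK,h_r].
\]
The $h_r$ are uniformly Lipschitz, so $|v_{j,r}-v_j|\le Cr$ outside $O$. Along a sequence $r\to0$, the functions $(v_{j,r}(rx)-h(y))/r$ converge to Euclidean solutions $w_j$ in the interior of $\{x_n\ge0\}\cup K$. They equal $\xi\cdot x$ on the boundary, and $w_j-\xi'\cdot x'-a_jx_n$ is bounded.

Apply Lemma~\ref{lem:bdry}(ii) to $w_j(Rx)/R$ as $R\to\infty$. It shows that $(w_j-\xi'\cdot x')/x_n\to a_j$ uniformly on the hemispheres $\{|x|=R,\ x_n>0\}$. By comparison, $w_1\ge\xi\cdot x\ge w_2$ everywhere, and the first inequality is strict far out on the axis $\R\xi$. By Lemma~\ref{lem:ray}, the inward derivative of $w_1$ at the center of the bottom of $K$ exceeds $|\xi|$. That of $w_2$ is at most $|\xi|$.

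By Lemma~\ref{lem:bdry}(ii), $dv_{1,r}\ne dv_{2,r}$ at the center of the bottom of $rK$ for some small $r$. Since $h_r$ is constant on that bottom, this contradicts Step 1.
\end{proof}

Let $d_j$ be the length distance of $M_j$, and define
\[
\delta_j=d_j(\cdot,\partial M_j),\qquad\bar d_j(p,p')=\min\{d_j(p,p'),\ \delta_j(p)+\delta_j(p')\}.
\]

\begin{lemma}[Distances]\label{lem:dist}
For $p,p'\in\Omega\setminus\Gamma$, we have $\delta_1(p)=\delta_2(p)$ and $\bar d_1(p,p')=\bar d_2(p,p')$.
\end{lemma}

\begin{proof}
The numbers $\delta_j(p)$ and $\bar d_j(p,p')$ are the suprema of $h(p)$ and $h(p)-h(p')$ over $1$-Lipschitz functions vanishing on $\partial M_j$. Functions in $C_c^\infty(M_j^\circ)$ suffice. Let $h$ be such a smooth function on $M_1$.

Choose an accessible $O\Subset\Omega$ that contains $p,p'$ and is smoothly bounded in $M_1^\circ$. Cut $h$ off away from $\ol O$, and form $v_1$ and $v_2$. The cutoff does not change the Dirichlet data, so $v_1$ is $1$-Lipschitz. By Proposition~\ref{prop:transfer} and Lemma~\ref{lem:bdry}(i), $L_{v_2}\le1$ on $\Fr O\setminus\Gamma$. On the rest of the boundary, $v_2=0$. Lemma~\ref{lem:dec}, applied to $0$ and $v_2$ with any $\lambda>1$, gives $|\nabla v_2|\le1$.

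Thus $v_2$ is a $1$-Lipschitz function on $M_2$ that vanishes on $\partial M_2$ and agrees with $h$ at $p$ and $p'$. This proves $\delta_1\le\delta_2$ and $\bar d_1\le\bar d_2$. The argument is symmetric in the indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:local} with $O=\emptyset$ near each point of $\Gamma$. It shows that boundary normal coordinates define a common region. By Zorn's lemma there is a maximal common region $(\Omega,F)$. We claim that $M_1^\circ\subset\Omega$.

Suppose not. Then there is $x\in\Omega\setminus\Gamma$ such that $r=d_1(x,M_1\setminus\Omega)$ is less than a tenth of $\delta_1(x)=\delta_2(F(x))$, and less than a tenth of the injectivity radii of the two ambient manifolds. Let
\[
\Phi=\exp_{F(x)}\circ\,dF_x\circ\exp_x^{-1}:B(x,2r)\to B(F(x),2r).
\]
Suppose that $p\in\Omega$, and that $p\in B(x,2r)$ or $F(p)\in B(F(x),2r)$. Lemma~\ref{lem:dist} gives $d_1(p,x')=d_2(F(p),F(x'))$ for all $x'$ near $x$. The value and the gradient of this function at $x$ show that $p\in B(x,2r)$ and $F(p)=\Phi(p)$. So $F$ and $\Phi$ together define an injective map on $\Omega\cup B(x,2r)$.

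Choose $p_*\notin\Omega$ with $d_1(x,p_*)=r$, and a connected accessible set $O_0\Subset\Omega$ containing $x$. For $r/2<s<r$, put $O_s=O_0\cup B(x,s)$. The set $\ol{O_0}$ stays away from $p_*$, and its image stays away from $\Phi(p_*)$. Near these two points, use polar coordinates about $x$ and $F(x)$, with the radius shifted by $s$.

For $s$ close to $r$, the sets $G_j=M_j^\circ\setminus\ol{O_s}$ are then as in Section~\ref{sec:local}, with $R$ and $C_0$ independent of $s$. The hypothesis of Proposition~\ref{prop:local} holds by Proposition~\ref{prop:transfer}. Taking $r-s<cR$, we find that $\Phi$ is isometric on a ball about $p_*$. Adding this ball to $\Omega$ gives a larger common region. This contradiction proves the claim.

Thus $F:M_1^\circ\to M_2^\circ$ is an injective local isometry. It preserves the distance to the boundary by Lemma~\ref{lem:dist}, so it is proper and hence onto. It extends to an isometry of the metric completions $M_1$ and $M_2$. The extension is smooth, since it is smooth on a level set $\{\delta_1=\rho\}$ with $\rho$ small and commutes with the normal geodesic flow from this set. By construction it fixes $\Gamma$.
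\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:q}]
We use the amplitude scaling of \cite{Lin}. Let $u_{j,t}$ be the given solutions, and put $w_{j,t}=u_{j,t}/t$. Since $q_j\ge0$, the maximum principle gives $|w_{j,t}|\le\|f\|_\infty$. Hence $|\Dinfty w_{j,t}|\le Ct^{-2}$.

In small balls, compare with the strict supersolutions $K\,d(\cdot,z)^{1/2}$, first for $z\in\partial M_j$ and then for interior $z$. This gives a uniform H\"older bound. By stability and uniqueness of viscosity solutions, $w_{j,t}\to u_j^f$ uniformly as $t\to\infty$. Lemma~\ref{lem:bdry}(ii) then yields $\Lambda_{g_1}^\Gamma f=\Lambda_{g_2}^\Gamma f$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}[Scalar weights in the plane]
Let $g_j=c_j^2|dx|^2$ on a smooth bounded planar domain, with $c_j$ smooth and positive. The isometry in Theorem~\ref{thm:main} is then holomorphic and fixes a boundary arc, so it is the identity. Thus measurements on one arc determine the weight in the planar weighted infinity Laplacian.
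\end{remark}

\end{document}
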